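# Eulerian chaos for the two-dimensional stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional stochastic Navier–Stokes equations, with ordinary viscosity and no Galerkin truncation, can have a positive top Lyapunov exponent. The forcing is a fixed, spatially homogeneous, additive white noise, together with a one-mode Kolmogorov force crossed by a fast uniform stream. The main tool is a general finite-time criterion: the expected exponent at time $T$ differs from the true exponent by at most $C\log(R+T)/T$, where $R$ bounds all parameters of the equation.

## 1. Introduction

### 1.1 Setting

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ write mean-zero functions as $z=\sum_{k\ne0}z_ke_k$, with $e_k=e^{ik\cdot x}$. Let $\|z\|_m^2=\sum|k|^{2m}|z_k|^2$ and $\|\cdot\|=\|\cdot\|_0$. The vorticity equation is

$$d\omega=\big(\Delta\omega-U\cdot\nabla\omega+B(\omega,\omega)+f\big)dt+dW,\qquad B(\omega,\xi)=-(\nabla^\perp\Delta^{-1}\omega)\cdot\nabla\xi. \tag{1}$$

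Here $U\in\mathbb R^2$ is the conserved mean velocity and $f$ is a steady force. The coefficients $W_k$ are complex Brownian motions with $\mathbb E|W_k(1)|^2=\sigma_k^2$, independent apart from $W_{-k}=\overline{W_k}$. Any other viscosity reduces to this one by rescaling.

Fix an integer $r\ge10$. For $R\ge2$, call the data *$R$-admissible* if

$$|U|+\|f\|_r+\Big(\sum|k|^{2r}\sigma_k^2\Big)^{1/2}\le R,\qquad \sigma_k\ge R^{-1}|k|^{-r-2}.$$

For suitable $r$ this covers every power law $\sigma_k\asymp|k|^{-s}$ with $s>11$. There is a unique stationary measure, by the classical theory [KS], in which the skew term $U\cdot\nabla$ is harmless. Throughout, $(\omega(t))_{t\in\mathbb R}$ is the stationary solution.

Put $L_z\xi=B(z,\xi)+B(\xi,z)$, so that

$$L_{e_j}e_k=b(j,k)e_{j+k},\qquad b(j,k)=(j\times k)\big(|k|^{-2}-|j|^{-2}\big).$$

Let $J_{s,t}$ be the solution operator on $L^2$ of the linearized equation $\dot\xi=(\Delta-U\cdot\nabla+L_\omega)\xi$. By Kingman's theorem, almost surely

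$$\lambda_1:=\lim_{T\to\infty}\tfrac1T\log\|J_{0,T}\|=\inf_{T>0}\tfrac1T\,\mathbb E\log\|J_{0,T}\|.$$

The property $\lambda_1>0$ is called Eulerian chaos.

### 1.2 Previous results

Positivity is known for finite-dimensional models. Bedrossian, Blumenthal and Punshon-Smith [BBP1] proved it for a class of weakly damped systems including Lorenz-96. Bedrossian and Punshon-Smith [BP] treated Galerkin truncations of Navier–Stokes, and Agazzi, Mattingly and Melikechi [AMM] treated random splittings of Galerkin–Euler. Hairer and Stacy [HS] treat transverse exponents of truncated models. Lagrangian chaos [BBP2] concerns particle trajectories and does not determine the sign of $\lambda_1$.

For the PDE, positivity is stated as open in [BBP3]. Hairer, Punshon-Smith, Rosati and Yi [HPRY] proved $\lambda_1>-\infty$, with quantitative negative lower bounds. Lian, Liu and Lu [LLL] and Punshon-Smith and Rosati [PR] proved the Furstenberg–Khasminskii formula. The latter authors describe positivity as "widely open for SPDEs" and raise the question of convergence rates for finite-time exponents.

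For the deterministic equation, Cadiot [Ca] gave a computer-assisted proof of a horseshoe. A horseshoe does not determine the behaviour of typical trajectories.

### 1.3 Results

With all signs independent, let

$$\mathcal C=\{(\pm1,0),(\pm3,0),(\pm1,\pm1),(\pm2,\pm1)\},\qquad \mathcal D=\{(\pm2,0),(\pm4,0)\},\qquad \mathcal K=\mathcal C\cup\mathcal D.$$

**Theorem 1.** *Fix $\lambda_*>0$, $s>11$, and any positive amplitudes $\sigma_k\asymp|k|^{-s}$ for $k\notin\mathcal K$. Put $\sigma_k=\sigma_{\mathcal C}$ on $\mathcal C$ and $\sigma_k=\sigma_{\mathcal D}$ on $\mathcal D$. Take $\sigma_{\mathcal C}$ large enough, and then $\sigma_{\mathcal D}>0$ small enough. Then for all sufficiently large $N$, equation (1) with*

$$U=(0,N^5),\qquad f=N^3\cos x_2-N^8\sin x_2$$

*has $\lambda_1>\lambda_*$.*

The noise does not depend on $N$. By a Galilean transformation, the same holds for the equation with zero mean velocity, the same noise, and the travelling-wave force $f(x_2+N^5t)$.

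**Theorem 2.** *There is a constant $C$, depending only on $r$, such that for all $R$-admissible data and all $T\ge1$,*

$$0\le\frac1T\,\mathbb E\log\|J_{0,T}\|-\lambda_1\le\frac{C\log(R+T)}T.$$

*Consequently $\lambda_1$ is continuous on the set of $R$-admissible data, in the norms used to define that set.*

Thus the chaos in Theorem 1 persists under small admissible perturbations. Theorem 2 includes the case $U=0$, $f=0$. The conjecture that $\lambda_1>0$ in that case, for a fixed noise and all small viscosities, is not proved here.

The proof of Theorem 1 has two parts. First, the force creates a fast dispersion whose resonances isolate the sixteen modes $\mathcal K$, and the resulting finite system is chaotic. This gives exponential growth of $\|J_{0,T}\|$ when $T$ is any fixed multiple of $\log N$. Second, the error in Theorem 2 is logarithmic in the parameters, so growth on that time scale is enough.

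## 2. Proof of Theorem 2

We show that the norms $\|J_{s,t}\|$ are multiplicative up to polynomial factors. Approximate multiplicativity plays a similar role for Schrödinger cocycles in [GS].

In this section constants depend only on $r$. Parameters called $M$ are at least $2$, so constants can be absorbed into $M^C$.

### 2.1 Standard estimates

For every $p\ge1$,

$$\mathbb E\sup_{[0,1]}\|\omega\|_r^p+\mathbb E\|\omega(0)\|_{r+1}^2\le R^{C_p}. \tag{2}$$

This is standard [KS, Chapter 2]. To see that the dependence on $R$ is polynomial, first apply Itô's formula to powers of $\|\omega\|^2$. Then apply it to powers of $\|\omega\|_r^2$. The operator $U\cdot\nabla$ is skew, and product and interpolation inequalities give $|\langle B(\omega,\omega),\omega\rangle_r|\le\frac12\|\omega\|_{r+1}^2+C(1+\|\omega\|)^C$.

**Lemma 3.** *Suppose $|U|+\|\omega\|_r\le M$ on $[s,t]$, and let $0\le m\le8$.*

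*(a) $\|J_{s,t}\|_{H^m\to H^m}\le e^{CM^2(t-s)}$. If $t-s\le M^{-2}$, then*

$$\|J_{s,t}\|_{L^2\to H^8}\le C(t-s)^{-4},\qquad\|J_{s,t}-I\|_{H^{m+1}\to H^m}\le C\sqrt{t-s},\qquad\|J_{s,t}\|\ge1/C.$$

*(b) If $M^{-1}\le t-s\le M$, $\|v\|=1$ and $\|J_{s,t}v\|\ge e^{-M}$, then $\|J_{s,t}v\|_8\le M^C\|J_{s,t}v\|$. The same holds for $J_{s,t}^*$, with $\|\cdot\|_1$ in place of $\|\cdot\|_8$.*

*Proof.* The operator $\mathcal N=L_\omega-U\cdot\nabla$ satisfies $\|\mathcal N\xi\|_{m-1}\le CM\|\xi\|_m$ for $0\le m\le9$. The upper bounds in (a) are then the usual parabolic energy estimates.

For a nonzero solution put $q=\|\xi\|_1^2/\|\xi\|^2$. The classical log-convexity identity reads

$$\tfrac12\dot q\,\|\xi\|^2=-\|(\Delta+q)\xi\|^2-\langle\mathcal N\xi,(\Delta+q)\xi\rangle.$$

Together with the energy identity it gives

$$\dot q\le CM^2q,\qquad-2q-CM^2\le\tfrac d{dt}\log\|\xi\|\le-q/2+CM^2.$$

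Starting from $\cos x_1$ yields the lower bound in (a).

In (b), these inequalities give $\int_s^tq\le CM^3$. So $q\le CM^5$ at some time in $[t-M^{-2},t-M^{-2}/2]$, and hence on all of $[t-M^{-2}/2,t]$. Therefore $\|\xi(t-M^{-5})\|\le C\|\xi(t)\|$, and the smoothing bound finishes the proof. The bound on $q$ also applies to the adjoint equation, because $\|\mathcal N^*\zeta\|\le CM\|\zeta\|_1$. ∎

### 2.2 Four interactions connect any two directions

A *real mode* is a function $\cos(j\cdot x)$ or $\sin(j\cdot x)$ with $j\ne0$.

**Lemma 4.** *Let $\|\xi\|=\|\zeta\|=1$ and $\|\xi\|_8,\|\zeta\|_1\le M$. There are real modes $\phi_1,\dots,\phi_4$, of frequency at most $M^C$, such that*

$$|\langle L_{\phi_4}L_{\phi_3}L_{\phi_2}L_{\phi_1}\xi,\zeta\rangle|\ge M^{-C}.$$

*Proof.* By multilinearity it suffices to find complex exponentials with this property. Identify $\mathbb Z^2$ with $\mathbb Z[i]$. Writing $l=k+m$, define

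$$A_me_k=(l^2/k)\,e_l,\qquad A'_me_k=(l^2/\bar k)\,e_l.$$

*Step 1: approximation by two interactions.* Let $d\in\{1,1+i,i,-1+i\}$, $n\ge4(1+|m|)$ and $j=nd$. The coefficient of $e_l$ in $nL_{e_{m-j}}L_{e_j}e_k$ is zero if $j+k=0$, and otherwise equals

$$-n\,(j\times k)\big(|k|^{-2}-|j|^{-2}\big)\frac{\big(l\times(j+k)\big)\big(l\cdot(2j+k-m)\big)}{|j+k|^2|j-m|^2}.$$

It differs from

$$-\frac{2(d\times k)(l\times d)(l\cdot d)}{|d|^4|k|^2}$$

by at most $C(1+|m|)^3|k|^3/n$. For $|k|\le n/4$ this follows by expansion. For $|k|>n/4$ both quantities are $O(|k|^2)$, since $|b(j,k)|\le|j|/|k|+|k|/|j|$.

For $u=d/|d|$ we have

$$-8(u\times k)(l\times u)(l\cdot u)=u\,k\bar l^2-\bar u^3kl^2-u^3\bar k\bar l^2+\bar u\,\bar kl^2.$$

The four values of $u^2$ are distinct, so a Vandermonde inversion isolates each monomial. Thus $A_m$ and $A'_m$ are fixed linear combinations of the four operators $nL_{e_{m-nd}}L_{e_{nd}}$, up to an error of norm at most $C(1+|m|)^6/n$ from $H^6$ to $H^3$ and from $H^3$ to $L^2$.

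We will take $n$ to be a large power of $M$. It therefore suffices to find $|m|,|p|\le M^C$ with $|\langle A'_{p-m}A_m\xi,\zeta\rangle|\ge M^{-C}$.

*Step 2: choice of $p$ and $m$.* Put $\kappa(l)=l^2/\bar l$ and $\kappa(0)=0$. Then

$$\langle A'_{p-m}A_m\xi,\zeta\rangle=\sum_kc_k\,\kappa(k+m),\qquad c_k=\frac{(k+p)^2}k\,\xi_k\overline{\zeta_{k+p}}. \tag{3}$$

Each of $\xi,\zeta$ has a coefficient of size at least $1/(CM)$ at a frequency at most $2M$. So for some $|p|\le4M$, the function $F=\sum c_ke_{-k}$ satisfies $\|F\|_{L^2}\ge M^{-C}$ and $\|F\|_{C^1}\le M^C$.

Consider the distribution $G=\sum\kappa(l)e_l$. Since $\bar l\kappa(l)$ is a polynomial, $G$ is antiholomorphic away from $0$, with at most a pole at $0$. Since $\kappa$ is not a polynomial, $G$ does not vanish identically away from $0$.

Let $\chi$ be a fixed high power of $2-\cos x_1-\cos x_2$. Then $\Gamma=\chi G$ is a $C^1$ function with finitely many zeros, each of finite order. So $\{|\Gamma|<t\}$ has measure at most $Ct^c$ for some $c>0$, and

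$$\|F\|_{L^2}^2\le t^{-2}\|\Gamma F\|_{L^2}^2+Ct^c\|F\|_\infty^2.$$

Hence $\|\Gamma F\|_{L^2}\ge M^{-C}$. Since $\|\Gamma F\|_{C^1}\le M^C$, some Fourier coefficient of $\Gamma F$, at a frequency at most $M^C$, has size at least $M^{-C}$. These coefficients are the convolution of the sequence (3) with the finitely many coefficients of $\chi$. This gives the required $m$. ∎

### 2.3 Gluing two time intervals

**Proposition 5.** *For $M\ge R$ and $T,T'\in[M^{-1},M]$, the event*

$$\|J_{-T',0}\|\ge e^{-M},\qquad\|J_{0,T}\|\ge e^{-M},\qquad\|J_{-T',T}\|<M^{-C}\|J_{0,T}\|\,\|J_{-T',0}\|$$

*has probability at most $1/M$.*

*Proof.* We perturb the trajectory inside a window $(0,4\tau)$ and leave it exactly unchanged outside. Here $\tau\le1/(8M)$ is a negative power of $M$, chosen below.

*Step 1: reduction.* By (2), outside an event of probability $1/(2M)$ we have $|U|+\|\omega\|_r\le M^C$ on $[-M,M]$. For small $\tau$ this implies $\|J_{0,4\tau}\|\le2$.

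Choose unit vectors $v,v'$, as measurable functions of $J_{-T',0}$ and $J_{4\tau,T}$, with

$$\|J_{-T',0}v\|\ge\tfrac12\|J_{-T',0}\|,\qquad\|J_{4\tau,T}^*v'\|\ge\tfrac12\|J_{4\tau,T}\|.$$

Let $\xi,\zeta$ be the normalizations of these two images. They depend only on the path outside the window. With $X=\langle J_{0,4\tau}\xi,\zeta\rangle$ we get

$$\|J_{-T',T}\|\ge\tfrac18|X|\,\|J_{0,T}\|\,\|J_{-T',0}\|.$$

If both norms on the right are at least $e^{-M}$, Lemmas 3(b) and 4 show that one of the events

$$O_\phi=\big\{\|\xi\|_8\le M^{C_1},\ |\langle L_{\phi_4}\cdots L_{\phi_1}\xi,\zeta\rangle|\ge M^{-C_1}\big\}$$

occurs. Here $\phi$ ranges over at most $M^{C_2}$ quadruples of real modes of frequency at most $M^{C_1}$. The constants $C_1,C_2$ do not depend on $\tau$.

Put $p=M^{-C_2-1}/6$. It suffices to find $\epsilon\ge M^{-C}$ such that, for each $\phi$,

$$\mathbb P(O_\phi,\ |X|<\epsilon)\le3p. \tag{4}$$

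*Step 2: the perturbation.* By (2), for large $C_3$ and small $\tau$ the event

$$E=\Big\{\sup_{[0,4\tau]}\|\omega\|_r\le M^{C_3},\ \int_0^{4\tau}\|\omega\|_{r+1}^2\le1\Big\}$$

has probability at least $1-p$. Let $n=\lceil4p^{-16}\rceil$ and $\Theta=\{\theta_0/n,2\theta_0/n,\dots,\theta_0\}$, where $\theta_0\le1$ will be chosen after $\tau$.

Fix $\theta=(\theta_1,\dots,\theta_4)\in\Theta^4$ and put $\chi(t)=\frac\pi2|\sin(\pi t/\tau)|$. On $I_i=[(i-1)\tau,i\tau]$ solve

$$\dot z=(\Delta-U\cdot\nabla+L_\omega)z+\theta_i\chi B(z,z),\qquad z((i-1)\tau)=\phi_i.$$

Set $\omega^\theta=\omega+\theta_i\chi z$ on $I_i$, and $\omega^\theta=\omega$ outside the window. Direct substitution shows that $\omega^\theta$ solves (1) with the additional adapted force $h=\theta_i\chi'z$.

Since $\|B(z,z')\|_r\le C\|z\|_{r+1}\|z'\|_{r+1}$,

$$\tfrac d{dt}\|z\|_{r+1}^2+\|z\|_{r+2}^2\le C\big(\|\omega\|_{r+1}^2+\|z\|_{r+1}^2\big)\|z\|_{r+1}^2.$$

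So for small $\tau$, until one of the bounds defining $E$ fails,

$$\sup\|z\|_{r+1}^2+\int\|z\|_{r+2}^2\le M^C,\qquad\|z-\phi_i\|_r\le M^C\sqrt\tau\ \text{ on }I_i. \tag{5}$$

Here and in Step 3, $C$ does not depend on $\tau$ or $\theta_0$.

*Step 3: few perturbations make $X$ small.* Work on $E\cap O_\phi$. Let $J_i(\theta_i)$ be the linearized flow of $\omega^\theta$ across $I_i$. It depends only on $\theta_i$. Duhamel's formula gives

$$J_i(\theta_i)-J_i(0)=\theta_i\int_{I_i}\chi(t)\,J^\theta_{t,i\tau}L_{z(t)}J_{(i-1)\tau,t}\,dt.$$

Use $\int_{I_i}\chi=\tau$, (5) and Lemma 3(a). For distinct $\theta_i,\theta_i'\in\Theta$ and $m=0,2,4,6$ we obtain

$$J_i(\theta_i)-J_i(\theta'_i)=(\theta_i-\theta'_i)\,\tau\,(L_{\phi_i}+E_i),\qquad\|E_i\|_{H^{m+2}\to H^m}\le nM^C\sqrt\tau.$$

Let $X^\theta=\langle J_4(\theta_4)\cdots J_1(\theta_1)\xi,\zeta\rangle$. Call a box $\prod_i\{\theta_i,\theta_i'\}$ nondegenerate if $\theta_i\ne\theta_i'$ for all $i$. The alternating sum of $X^\theta$ over its sixteen vertices is obtained by replacing each factor by the difference above.

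Now fix $\tau\ge M^{-C}$ so small that this sum always has modulus at least

$$16\epsilon:=\tfrac12(\theta_0\tau/n)^4M^{-C_1}.$$

Then $Z=\{\theta\in\Theta^4:|X^\theta|<\epsilon\}$ contains no nondegenerate box.

We use the box argument of [CCW]. If $Z$ has density $d$, four applications of Cauchy–Schwarz show that at least a proportion $d^{16}$ of the pairs $(\theta,\theta')$ have all sixteen vertices in $Z$. Degenerate pairs have proportion at most $4/n$. Hence $d\le p$.

*Step 4: the perturbation barely changes the law.* Switch $h$ off when a bound defining $E$ first fails. By (5) and admissibility,

$$\int\sum_k|h_k|^2\sigma_k^{-2}\,dt\le\theta_0^2\tau^{-2}M^C.$$

Choose $\theta_0\ge M^{-C}$ making this at most $p^2$. By Girsanov's theorem and Pinsker's inequality, the law of the solution with the additional force is within total variation distance $p$ of the law of $\omega$. On $E$ that solution is $\omega^\theta$, which has the same $\xi$ and $\zeta$ as $\omega$. Therefore

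$$\mathbb P(O_\phi,\ |X|<\epsilon)\le\mathbb P(E\cap O_\phi,\ |X^\theta|<\epsilon)+2p.$$

Averaging over $\theta$ and using Step 3 gives (4). ∎

### 2.4 Conclusion

Define the loss at a junction by

$$D_{T',T}=\log\|J_{-T',0}\|+\log\|J_{0,T}\|-\log\|J_{-T',T}\|\ge0.$$

**Lemma 6.** *For $T,T'\ge1$,*

$$\big\|\log\|J_{0,T}\|\big\|_{L^4(\mathbb P)}\le(R+T)^C,\qquad\|D_{T',T}\|_{L^2(\mathbb P)}\le C\log(R+T+T').$$

*Proof.* Let $M\ge(R+T)^C$ with $C$ large. By (2), outside an event of probability $M^{-20}$ we have $|U|+\|\omega\|_r\le M$ on $[0,T]$. Then $\log\|J_{0,T}\|\le M^4$.

Divide $[0,T]$ into $n=\lceil TM^2\rceil\le M^3$ equal intervals. On each of them $\|J\|\ge1/C$, by Lemma 3(a). Join them one at a time using Proposition 5, with $M^{23}$ in place of $M$. Outside a further event of probability $M^{-20}$, induction gives

$$\log\|J_{0,iT/n}\|\ge-Ci\log M\ge-M^4.$$

Thus $\mathbb P(|\log\|J_{0,T}\||>x)\le2x^{-5}$ for $x\ge(R+T)^C$, which proves the first bound.

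Proposition 5 now gives $\mathbb P(D_{T',T}>C\log M)\le5/M$ for all $M\ge(R+T+T')^C$. This proves the second bound. ∎

*Proof of Theorem 2.* Put $\Lambda(T)=T^{-1}\mathbb E\log\|J_{0,T}\|$. By Lemma 6,

$$0\le\Lambda(T)-\Lambda(2T)\le C\log(R+T)/T.$$

Summing over $T,2T,4T,\dots$ proves the estimate.

Along a convergent sequence of $R$-admissible data, the stationary solutions are tight in $C([0,T];H^2)$, by (2) and the equation. They therefore converge in law to the stationary solution for the limiting data. The operator $J_{0,T}$ depends continuously on the path, and Lemma 6 gives uniform integrability. So $\Lambda(T)$ is continuous in the data, and so is its uniform limit $\lambda_1$. ∎

## 3. A chaotic system of sixteen modes

Let $P$ be the projection onto the modes in $\mathcal K$, and $P^\perp=I-P$. On the range of $P$ consider

$$dY=F(Y)\,dt+P\,dW,\qquad F(y)=\Delta y+PB(y,y),\qquad A(y):=DF(y)=\Delta+PL_y. \tag{6}$$

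When $\sigma_{\mathcal C},\sigma_{\mathcal D}>0$, this equation is elliptic and $\|y\|^2$ is a Lyapunov function. So it mixes exponentially in total variation, with prefactor $C(1+\|Y(0)\|^2)$. Let $\lambda$ be its top Lyapunov exponent.

We use the following theorem.

> **[BBP1, Theorem C].** Consider $dx=(\mathsf B(x,x)+\varepsilon\mathsf Ax)dt+\sum X_k\,dW^k$ on $\mathbb R^n$. Assume the $X_k$ are constant, $\mathsf A$ is symmetric negative definite, and $\mathsf B(x,x)$ is a nonzero, divergence-free quadratic field with $x\cdot\mathsf B(x,x)=0$. Assume that the process of positions and unit tangent vectors satisfies the parabolic Hörmander condition, uniformly in $\varepsilon\in(0,1)$ on bounded sets, and has a unique stationary density. Then its top exponent satisfies $\lambda_1^\varepsilon/\varepsilon\to\infty$ as $\varepsilon\to0$.

**Proposition 7.** *The exponent $\lambda$ exceeds any given number if $\sigma_{\mathcal C}$ is large enough and then $\sigma_{\mathcal D}>0$ is small enough.*

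*Proof.* If $j,k\in\mathcal K$ and $j+k\in\mathcal D$, then $j,k$ are parallel or have equal length, so $b(j,k)=0$. Hence the $\mathcal D$-component of $Y$ is an Ornstein–Uhlenbeck process. Also, the twelve-dimensional real space $V$ of modes in $\mathcal C$ is invariant under every $A(y)$.

First let $\sigma_{\mathcal D}=0$ and restrict (6) to $V$. The scaling $Y(t)=\varepsilon^{-1}x(t/\varepsilon)$, with $\sigma_{\mathcal C}=\varepsilon^{-3/2}$, puts it in the form above, and its exponent is $\lambda_1^\varepsilon/\varepsilon$. We check the hypotheses on the tangent process.

Let $\mathfrak g$ be the Lie algebra generated by the operators $PL_z|_V$, $z\in V$. Its complexification is generated by

$$H_je_k=b(j,k)\mathbf 1_{j+k\in\mathcal C}\,e_{j+k},\qquad j,k\in\mathcal C.$$

*A rank-one element.* Put $o=(1,0)$, $p=(1,1)$ and $q=(2,1)$. The operator $E=[H_o,[H_q,H_p]]$ shifts frequencies by $2q$, so it kills every $e_k$ except $e_{-q}$. Expanding the commutator gives

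$$Ee_{-q}=2\,b(o,p)\,b(q,-o)\,b(q,-p)\,e_q\ne0.$$

Using $E$ and its complex conjugate, we see that $\mathfrak g$ contains $\mathfrak{sl}(V_q)$, where $V_q$ is the real plane of the modes $\pm q$.

*Irreducibility.* Join $k$ to $l$ in $\mathcal C$ if $l-k\in\mathcal C$ and $b(l-k,k)\ne0$. The scalene triads

$$(1,0)+(1,\pm1)=(2,\pm1),\qquad(2,1)+(1,-1)=(3,0)$$

show that this directed graph is strongly connected. A word in the $H_j$ therefore takes any nonzero vector to one with a nonzero $e_{-q}$ coordinate. Applying $E$ and further words gives every $e_l$. So $\mathfrak g$ acts irreducibly.

*Transitivity.* Let $G$ be the connected group with Lie algebra $\mathfrak g$, and let $v\ne0$. By irreducibility and analyticity, $g^{-1}v$ has a nonzero $V_q$-component for a dense set of $g\in G$. For these $g$,

$$\mathfrak gv\supset g\,\mathfrak{sl}(V_q)\,g^{-1}v=gV_q.$$

Hence $\mathfrak gv=V$.

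*The hypotheses.* Bracket the lifted drift with a constant field $z\in V$. The component of the result along the sphere is the field induced by $PL_z$, which is independent of $x$ and $\varepsilon$. The noise spans the base directions, so transitivity gives the uniform Hörmander condition.

The position $x$ can be steered along any smooth path. Holding it at $z/\tau$ for a time $\tau\to0$ applies $\exp(PL_z)$ to the tangent vector. So the joint process is approximately controllable. Together with hypoellipticity, this gives a unique stationary measure $m_0$, which has a density. By the quoted theorem and the Furstenberg–Khasminskii formula, the exponent

$$\lambda^0=\int\langle v,A(y)v\rangle\,dm_0$$

tends to infinity with $\sigma_{\mathcal C}$.

*Restoring $\sigma_{\mathcal D}$.* For $\sigma_{\mathcal D}>0$, take any stationary measure $m$ for the pair consisting of $Y$ and a unit tangent vector in $V$. Then $\lambda\ge\int\langle v,A(y)v\rangle\,dm$. As $\sigma_{\mathcal D}\to0$ these measures have bounded second moments. Every limit is stationary for $\sigma_{\mathcal D}=0$ and has $y\in V$ almost surely, so it equals $m_0$. Hence $\liminf\lambda\ge\lambda^0$. ∎

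## 4. Isolating the sixteen modes

From now on the noise is fixed, and $U,f$ are as in Theorem 1. Constants may depend on the noise but not on $N$. Put

$$\ell=\log N,\qquad I_N=[-\ell^2,\ell^2],\qquad\delta=N^{-1/16}.$$

Write $X\prec X'$ if $|X|\le\ell^CX'$ for large $N$. An event is *overwhelming* if its complement has probability $O(N^{-p})$ for every $p$.

Resonant averaging for randomly forced flows appears in [KM], where the dispersion comes from the Coriolis term. Here it is produced by the force.

### 4.1 The moving frame

The shear $\omega^0=N^3\cos x_2$ is a steady solution of (1) without noise. Put $w(t,x)=(\omega-\omega^0)(t,x+Ut)$. The translated noise has the same law, and we still call it $W$. The solution and its linearization satisfy

$$dw=\big(\mathcal Lw+\Delta w+B(w,w)\big)dt+dW,\qquad\dot\xi=\mathcal L\xi+\Delta\xi+L_w\xi. \tag{7}$$

Translation does not change $\|J_{s,t}\|$. With $\mathbf n=(0,1)$, $\vartheta=e^{iN^5t}$ and $\gamma_k=1-|k|^{-2}$,

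$$\mathcal L=\tfrac{N^3}2(\vartheta L_++\bar\vartheta L_-),\qquad L_\pm e_k=\pm k_1\gamma_k\,e_{k\pm\mathbf n}.$$

Following Marchioro [Ma], we use enstrophy minus energy:

$$\langle z,z'\rangle_*=\sum\gamma_kz_k\overline{z_k'}.$$

Polarizing $\langle z,B(z,z)\rangle_*=0$ gives

$$\langle\xi,L_z\xi\rangle_*+\langle z,B(\xi,\xi)\rangle_*=0. \tag{8}$$

In particular $\langle\xi,\mathcal L\xi\rangle_*=0$. Hence

$$d\|w\|_*^2=\Big(-2\|\nabla w\|_*^2+\sum\gamma_k\sigma_k^2\Big)dt+2\langle w,dW\rangle_*. \tag{9}$$

The process $\|w\|_*=\|\omega\|_*$ is stationary. The usual exponential martingale estimate applied to (9) gives, uniformly in $N$,

$$\mathbb E\exp\Big(c\sup_{[0,T]}\|w\|_*^2+c\int_0^T\|\nabla w\|_*^2\Big)\le Ce^{CT}. \tag{10}$$

Likewise $\mathbb E\exp(c\int_0^T\|Y\|^2)\le Ce^{CT}$ for the stationary solution of (6).

### 4.2 The dispersion relation and its resonances

Define

$$S(t)=I+\frac i{2N^2}(\vartheta L_+-\bar\vartheta L_-)-\frac1{8N^4}(\vartheta^2L_+^2+\bar\vartheta^2L_-^2).$$

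A direct calculation gives

$$\dot S+S\mathcal L=\frac{iN}4[L_+,L_-]-\frac1{16N}(\vartheta^2L_+^2+\bar\vartheta^2L_-^2)(\vartheta L_++\bar\vartheta L_-). \tag{11}$$

The commutator is diagonal:

$$\tfrac14[L_+,L_-]e_k=g(k)e_k,\qquad g(k)=\frac{k_1^2k_2\,\gamma_k}{|k+\mathbf n|^2|k-\mathbf n|^2},$$

with $g(k)=0$ when $k_1=0$. Call $j+k=m$ *resonant* if $g(j)+g(k)=g(m)$.

**Lemma 8.** *Let $j+k=m$ and $b(j,k)\ne0$. If $m\in\mathcal K$, the triple is resonant exactly when $j,k\in\mathcal K$. If $m=\pm\mathbf n$ and the triple is resonant, then $j,k\notin\mathcal K$.*

*Proof.* The function $g$ is even in $k_1$ and odd in $k_2$, and it vanishes exactly on the axes. Off the axes, with $x=k_1^2$ and $s=k_2^2$,

$$\frac{k_2}{g(k)}=x+2s+3+\frac{s(s-1)}x+\frac4{x+s-1}. \tag{12}$$

So $g(k)=k_2/10$ on $\mathcal K$, and every triple in $\mathcal K$ is resonant. Conversely, take a resonant triple.

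*Case $m\in\mathcal K$, $m_2=0$.* Since $b(j,k)\ne0$, we have $j_2=-k_2\ne0$ and $x':=j_1^2\ne x$. Resonance says $g(j_1,k_2)=g(k_1,k_2)$, which forces $x,x'>0$. By (12),

$$xx'-s(s-1)=\frac{4xx'}{(x+s-1)(x'+s-1)}.$$

Suppose $s\ge4$. The right side lies in $(0,4)$, so the perfect square $xx'$ exceeds $s(s-1)$ and is therefore at least $s^2$. The left side is then at least $s\ge4$, a contradiction. So $s=1$ and $xx'=4$, which gives $j,k\in\mathcal K$.

*Case $m\in\mathcal K$, $m_2=\pm1$.* By symmetry assume $m_2=1$ and $k_2\ge1$. Then $g(j)\le0$, so $g(k)\ge1/10$.

- If $k_2\ge3$, the right side of (12) exceeds $4s>10k_2$. This is impossible.
- If $k_2=2$, (12) forces $x=4$ and $g(k)=7/65$. Then $j_2=-1$ and $g(j)=-1/130$. By (12) this is impossible, since $|j_1|\le4$.
- If $k_2=1$, then $j_2=0$ and $g(k)=1/10$. So $x\in\{1,4\}$ and $j,k\in\mathcal K$.

*Case $m=\pm\mathbf n$.* By symmetry let $m=\mathbf n$ and suppose $j\in\mathcal K$. Resonance says $g(j_1,j_2)=g(j_1,j_2-1)$. For $j_2\in\{0,1\}$ exactly one side vanishes. For $j_2=-1$ the left side is $-1/10$, while the right side is $-2/25$ or $-7/65$. ∎

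### 4.3 Averaging

**Lemma 9.** *With overwhelming probability, $\sup_{I_N}\|w\|\prec1$.*

*Proof.* By (10), with overwhelming probability $\|w\|_*\le\ell$ on $[-2\ell^2,\ell^2]$. It remains to bound $\Pi w$, where $\Pi$ projects onto $|k|=1$.

Put $w^\circ=w-\Pi w$ and

$$a(t)=\Pi Sw(t)-\int_{-2\ell^2}^te^{-(t-u)}\,\Pi S\,dW(u).$$

With overwhelming probability the Gaussian integral is $\prec1$ on this interval. Since $L_\pm\Pi=0$, we get $\|a-\Pi w\|\prec1$. Now use (11), the vanishing of $g$ on $|k|=1$, and $B(\Pi w,\Pi w)=0$. They give

$$\dot a=-a+\Pi L_aw^\circ+h,\qquad\|h\|\prec1+N^{-2}\|a\|.$$

Enstrophy conservation gives $\langle a,L_aw^\circ\rangle=-\langle w^\circ,B(a,a)\rangle=0$. So $\frac d{dt}\|a\|^2\le-\|a\|^2+\ell^C$.

By (2) and Markov's inequality, $\|a(-2\ell^2)\|^2\le e^{\ell^2}$ with overwhelming probability. The claim follows. ∎

For $z=w$ or $z=\xi$, define

$$\tilde z_k=e^{-iNg(k)t}z_k,\qquad\hat z_k=e^{-iNg(k)t}(Sz)_k.$$

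Put $h^w=\Delta w+B(w,w)$ and $h^\xi=\Delta\xi+L_w\xi$. By (11) and the bound $|B(z,z')_k|\le|k|\,\|z\|\,\|z'\|$,

$$\begin{gathered}d\hat z_k=e^{-iNg(k)t}\big[(h^z_k+\epsilon_k)dt+(S\,dW)_k\big],\\ |\epsilon_k|+|\hat z_k-\tilde z_k|\le CN^{-1}|k|^4(1+\|w\|)\|z\|.\end{gathered} \tag{13}$$

The noise term is absent when $z=\xi$.

**Lemma 10.** *The following holds with overwhelming probability. Let $[s,t]\subset I_N$, and let $\xi$ be any solution of the linearized equation with $\sup_{[s,t]}\|\xi\|\le1$. Let $m\in\mathcal K\cup\{\pm\mathbf n\}$, $z,z'\in\{w,\xi\}$ and $\psi\in\{1,\tilde w_{-m},\tilde\xi_{-m}\}$. Then*

$$\Big|\int_s^t\psi\,\Big[e^{-iNg(m)u}(L_zz')_m-\sum_{j+k=m\ \mathrm{resonant}}b(j,k)\,\tilde z_j\tilde z'_k\Big]du\Big|\le\delta.$$

*For $m\in\mathcal K$, the resonant sum equals $(L_{P\tilde z}P\tilde z')_m$.*

*Proof.* The last statement is Lemma 8.

Put $K=N^{1/30}$. Since $|b(m-k,k)|\le C|k|^{-2}$, Lemma 9 shows that the terms with $|k|>K$ contribute $\prec K^{-2}$.

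Each remaining nonresonant term has the form $b(j,k)\int e^{i\Omega u}\varphi(u)\,du$, where

$$\varphi=\psi\tilde z_j\tilde z'_k,\qquad\Omega=N\big(g(j)+g(k)-g(m)\big).$$

The number $g(k)$ is rational, with denominator at most $C|k|^6$. So $|\Omega|\ge cNK^{-12}$.

By (13) and the Hölder regularity of Gaussian martingales, with overwhelming probability all these functions satisfy

$$|\varphi|\prec1,\qquad|\varphi(u)-\varphi(u')|\prec K^4\big(|u-u'|^{1/3}+N^{-1}\big).$$

Shifting the integration variable by $\pi/|\Omega|$ shows that the integral is $\prec K^8N^{-1/3}$. Summing over $k$ costs a logarithm. The total is $\prec K^{-2}+K^8N^{-1/3}=2N^{-1/15}$, which is at most $\delta$ for large $N$. ∎

We now record three consequences. Put

$$\varrho(t)=\|\nabla P^\perp w(t)\|_*,\qquad Q=\sum_{k\notin\mathcal K}\sigma_k^2.$$

**Lemma 11.** *There is a continuous process $y$ in the range of $P$, and an absolute constant $C_*$, with the following properties.*

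*(a) Let $Y$ be the stationary solution of (6). For every Borel set $\mathcal A$ of paths on $[0,\ell^2]$ and every $p$,*

$$\mathbb P(y\in\mathcal A)\le2\,\mathbb P(Y\in\mathcal A)^{1/2}+C_pN^{-p}.$$

*(b) With overwhelming probability, $\|y\|\prec1$ on $[0,\ell^2]$ and the following holds. For any solution $\xi$ with $P^\perp\xi(0)=0$, put $v=P\tilde\xi$ and $\Xi(t)=\sup_{[0,t]}\|\xi\|$. Then for $t\le\ell^2$,*

$$\Big\|v(t)-v(0)-\int_0^tA(y)v\Big\|\prec\delta\,\Xi(t), \tag{14}$$

$$\|P^\perp\xi(t)\|^2\le\int_0^t\rho\,\|\xi\|^2+C\delta\,\Xi(t)^2,\qquad\rho:=C_*(1+\varrho^{4/3}). \tag{15}$$

*(c) If $T\le\ell^2$ and $T\to\infty$ with $N$, then in probability*

$$\frac1T\sup_{0\le s\le t\le T}\Big(\int_s^t\rho-C_*(2+Q)(t-s)\Big)\to0.$$

*Proof.* (a) Put $x=P\tilde w$, $t_0=-\ell^2$ and

$$y(t)=x(t_0)+\int_{t_0}^tF(x)\,du+\beta(t),\qquad\beta(t)=\sum_{k\in\mathcal K}e_k\int_{t_0}^te^{-iNg(k)u}\,dW_k.$$

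The process $\beta$ is a Brownian motion with the covariance of $PW$. By (13) and Lemmas 9 and 10, with overwhelming probability $\|x-y\|\prec\delta$ on $I_N$. Thus

$$dy=(F(y)+h)dt+d\beta,$$

where $h=F(x)-F(y)$ is adapted and $\|h\|\prec\delta$ with overwhelming probability.

Replace $h$ by $h\mathbf 1_{\|h\|\le\sqrt\delta}$ in this equation. With overwhelming probability the solution is unchanged. By Girsanov's theorem, the modified solution solves (6) under a measure $\mathbb Q$ with

$$\mathbb E_{\mathbb Q}(d\mathbb P/d\mathbb Q)^2\le e^{C\delta\ell^2}\le2.$$

Its initial value is $\prec1$ with overwhelming probability, and it has time $\ell^2$ to mix before time $0$. Exponential mixing and Cauchy–Schwarz give (a).

(b) Estimate (14) follows from (13), Lemma 10 and $\|x-y\|\prec\delta$.

For (15), put $\mathcal R=\|P^\perp\xi\|_*^2+2|\xi_{\mathbf n}|^2$. The only modes with $|k|=1$ outside $\mathcal K$ are $\pm\mathbf n$, so $\mathcal R\ge\frac12\|P^\perp\xi\|^2$. By (8) and (13),

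$$\begin{aligned}
\tfrac12\tfrac d{dt}\|\xi\|_*^2&=-\|\nabla\xi\|_*^2-\langle Pw,B(\xi,\xi)\rangle_*-\langle P^\perp w,B(\xi,\xi)\rangle_*,\\
\tfrac12\tfrac d{dt}\|P\hat\xi\|_*^2&=-\|\nabla P\xi\|_*^2+\langle P\xi,L_w\xi\rangle_*+O(\ell^CN^{-1}\|\xi\|^2),\\
\tfrac d{dt}|\xi_{\mathbf n}|^2&=-2|\xi_{\mathbf n}|^2+2\operatorname{Re}\,\xi_{-\mathbf n}(L_w\xi)_{\mathbf n}.
\end{aligned}$$

Subtract the second line from the first, add the third, and integrate. The nonlinear terms are handled as follows.

- By Lemma 10, the terms containing $Pw$ and $P\xi$ may be replaced by $-\langle x,B(v,v)\rangle_*-\langle v,L_xv\rangle_*$, with total error $C\delta\Xi^2$. This expression vanishes by (8).
- By Lemma 8, the resonant part of $(L_w\xi)_{\mathbf n}$ contains only coefficients $w_j$ with $j\notin\mathcal K\cup\{\pm\mathbf n\}$. It is at most $C\varrho\|\xi\|$.
- Integration by parts and Ladyzhenskaya's inequality give $|\langle P^\perp w,B(\xi,\xi)\rangle_*|\le C\varrho\|\xi\|^{3/2}\|\xi\|_1^{1/2}$.

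Therefore

$$\tfrac12\mathcal R(t)\le\int_0^t\Big(-\tfrac12\|P^\perp\xi\|_1^2+C\varrho\|\xi\|^{3/2}\|\xi\|_1^{1/2}\Big)+C\delta\,\Xi(t)^2,$$

where the constant inside the integral is absolute. Since $\|\xi\|_1\le\|P^\perp\xi\|_1+4\|\xi\|$, Young's inequality gives (15).

(c) Subtract Itô's formula for $\|P\hat w\|_*^2$ from (9). By Lemma 10, the nonlinear term averages to a multiple of $\langle x,B(x,x)\rangle_*=0$. So with overwhelming probability, for all $0\le s\le t\le T$,

$$2\int_s^t\varrho^2\le Q(t-s)+\|w(s)\|_*^2+\mathcal M(t)-\mathcal M(s)+1.$$

Here $\mathcal M$ is a martingale with $\mathcal M(0)=0$ and $d\langle\mathcal M\rangle\le C\|w\|_*^2\,dt$. By (10) and stationarity, $\sup_{[0,T]}\|w\|_*^2=O(\log T)$ and $\sup_{[0,T]}|\mathcal M|=O(\sqrt T)$ in probability. Finally, $\rho\le C_*(2+\varrho^2)$. ∎

## 5. Proof of Theorem 1

Neither $C_*$ nor $Q$ depends on $\sigma_{\mathcal C},\sigma_{\mathcal D}$. By Proposition 7, we may choose these two amplitudes so that

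$$\lambda>\max\{\lambda_*,\,C_*(2+Q)\}.$$

We prove that $\liminf_{N\to\infty}\lambda_1\ge\lambda$. For large $N$ the data are $N^9$-admissible.

Let $\Phi_{s,t}$ be the fundamental matrix of $\dot v=A(y)v$, and put $\alpha=1/100$. For $T\le\ell^2$, let $\mathcal G_T$ be the event that the conclusions of Lemma 11(b) hold and that, for all $0\le s\le t\le T$,

$$\|\Phi_{s,t}\|\le N^\alpha e^{\lambda(t-s)},\qquad e^{\int_s^t\rho}\le N^\alpha e^{2\lambda(t-s)},\qquad\|\Phi_{0,T}\|\ge N^{-\alpha}e^{\lambda T}. \tag{16}$$

**Step 1. On $\mathcal G_T$ we have $\|J_{0,T}\|\ge\frac12N^{-\alpha}e^{\lambda T}$, for large $N$.**

Start $\xi$ from a unit vector $v(0)$ realizing $\|\Phi_{0,T}\|$. Put $Z=\sup_{[0,T]}e^{-\lambda t}\|\xi(t)\|$, so that $\Xi(t)\le Ze^{\lambda t}$. If $\mathcal E(t)$ is the error in (14), variation of constants gives

$$v(t)-\Phi_{0,t}v(0)=\mathcal E(t)+\int_0^t\Phi_{s,t}A(y(s))\mathcal E(s)\,ds.$$

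Hence

$$\|v(t)-\Phi_{0,t}v(0)\|\prec\delta N^\alpha Ze^{\lambda t}. \tag{17}$$

Combining this with (15),

$$\|\xi(t)\|^2\le Z_1^2e^{2\lambda t}+\int_0^t\rho\|\xi\|^2,\qquad Z_1\prec N^\alpha+(\delta N^\alpha+\delta^{1/2})Z.$$

By (16), $\int_0^T\rho\prec1$. Gronwall's inequality and (16) then give $Z\prec N^{\alpha/2}Z_1$. Since $\delta=N^{-1/16}$, the terms containing $Z$ can be absorbed, and $Z\le N^{2\alpha}$.

The error (17) at time $T$ is therefore $\prec\delta N^{3\alpha}e^{\lambda T}$. This is less than $\frac12N^{-\alpha}e^{\lambda T}$, because $4\alpha<1/16$. Since $\|J_{0,T}\|\ge\|v(T)\|$, the claim follows.

**Step 2. For each fixed $L>0$, $\mathbb P(\mathcal G_{L\ell})\to1$.**

Put $T=L\ell$, so that $N^\alpha=e^{\alpha T/L}$. The condition on $\rho$ follows from Lemma 11(c). By Lemma 11(a), it suffices to check the other two conditions in (16) with $Y$ in place of $y$.

Kingman's theorem gives $\log\|\Phi_{0,T}\|=\lambda T+o(T)$. Given $\eta>0$, choose $T_0$ with $\mathbb E\log\|\Phi_{0,T_0}\|\le(\lambda+\eta)T_0$. Apply Birkhoff's theorem to $\log\|\Phi\|$ and $\int\|A(Y)\|$ on successive blocks of length $T_0$. Almost surely,

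$$\log\|\Phi_{s,t}\|\le(\lambda+\eta)(t-s)+o(T)$$

uniformly in $0\le s\le t\le T$. Now take $\eta<\alpha/L$.

**Step 3. Control of the exceptional event.**

Put $X_T=\max(0,-\log\|J_{0,T}\|)$, and let $T_1=\epsilon\ell$ with $\epsilon$ small. Conditions (16) hold for $T=T_1$ whenever

$$\lambda T_1+\int_0^{T_1}\big(\|A(y)\|+\rho\big)\le\alpha\ell.$$

Let $\Sigma=\int_0^{T_1}(\|y\|^2+\|\nabla w\|_*^2)$. By Hölder's inequality, the left side is at most $CT_1+CT_1^{1/3}\Sigma^{2/3}$. So failure forces $\Sigma\ge c\ell/\sqrt\epsilon$.

Use (10), its analogue for $Y$, and Lemma 11(a). For any prescribed $p$, they allow us to fix $\epsilon$ so that $\mathbb P(\mathcal G_{T_1}^c)\le N^{-p}$ for large $N$. Step 1 and the first bound of Lemma 6 give

$$\|X_{T_1}\|_{L^2}\le\ell+N^CN^{-p/4}\le2\ell,$$

once $p$ is large enough.

Now fix an integer $n$ and let $T=nT_1$. Join $n$ consecutive blocks, using the second bound of Lemma 6 at each junction. This gives $\|X_T\|_{L^2}\le Cn\ell$. By Step 2 and Cauchy–Schwarz,

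$$\mathbb E\big[X_T\mathbf 1_{\mathcal G_T^c}\big]=o(\ell).$$

**Step 4. Conclusion.**

For $T=n\epsilon\ell$, Steps 1–3 give

$$\mathbb E\log\|J_{0,T}\|\ge\lambda T-\alpha\ell-o(\ell).$$

Theorem 2, with $R=N^9$, now yields

$$\liminf_{N\to\infty}\lambda_1\ge\lambda-\frac C{n\epsilon}.$$

The constants $C$ and $\epsilon$ do not depend on $n$. Letting $n\to\infty$ gives $\liminf_{N\to\infty}\lambda_1\ge\lambda>\lambda_*$. ∎
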